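\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\bv}{\mathbf v}
\newcommand{\Fr}{\mathbf F}
\newcommand{\Fil}{\operatorname{Fil}}

\begin{document}

\title{Lattice quadrilaterals of large prime denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be a sufficiently large prime. We classify the Euclidean quadrilaterals, convex or not, whose angles are multiples of $\pi/\ell$ and which have Veech's lattice property. Up to similarity there are exactly three: a rhombus, a dart and a kite. No assumption is made on the side lengths. The proof determines the conformal modulus of such a quadrilateral by interpolating crystalline Frobenius $p$-adically in the Schwarz--Christoffel exponents.
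\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\ell\geq 7$ be a prime. Let $\cQ$ be a simple Euclidean quadrilateral with interior angles $\pi\theta_1,\dots,\pi\theta_4$, where $\theta_i\in\frac1\ell\ZZ$ and $\theta_i\neq1$. Reflecting $\cQ$ in its sides produces a translation surface $(X,\omega)$ of genus $\ell-1$, the \emph{unfolding} of $\cQ$. One calls $\cQ$ a \emph{lattice polygon} if the derivatives of the affine automorphisms of $(X,\omega)$ form a lattice in ${\rm SL}_2(\RR)$. Veech \cite{Ve} showed that the billiard flow on a lattice polygon is, in each direction, either periodic or uniquely ergodic.

The classification of lattice polygons has been an open problem since Veech's work. The purpose of this article is to solve it for quadrilaterals of large prime denominator. Quadrilaterals present a difficulty that triangles do not: each choice of angles leaves a continuous family of shapes, and one has to decide the question for every member of that family.

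\subsection{Results}

\begin{theorem}\label{thm:main}
There is a constant $\ell_0$ such that the following holds for every prime $\ell\geq\ell_0$. The quadrilateral $\cQ$ is a lattice polygon if and only if, for some cyclic numbering of its vertices, it is symmetric about the diagonal joining the first and third vertices and $(\ell\theta_1,\dots,\ell\theta_4)$ is one of
\[
(1,\ \ell-1,\ 1,\ \ell-1),\qquad (1,\ 1,\ 2\ell-3,\ 1),\qquad \left(2,\ \tfrac{\ell-1}2,\ \ell-1,\ \tfrac{\ell-1}2\right).
\]
\end{theorem}

The proof is given in \S\ref{sec:billiards}. The three examples come from the lattice triangles of Veech \cite{Ve} and Ward \cite{Wa}; the content of the theorem is that there are no others. The constant $\ell_0$ is not made effective, and composite denominators are not treated.

\begin{remark}
Acute and right lattice triangles were classified by Kenyon--Smillie \cite{KS} and Puchta \cite{Pu}. Strongly obtuse ones were classified by Larsen--Norton--Zykoski \cite{LNZ}, using a criterion of Mirzakhani--Wright \cite{MW}. For quadrilaterals, much of the earlier work constructs examples: Bouw--M\"oller \cite{BM} found series with unbounded even denominators, and \cite{MMW,EMMW} contain infinite families of lattice quadrilaterals with fixed angles, such as $(1,1,1,9)\frac\pi6$. These families show why a computation of the orbit closure of a generic quadrilateral with given angles cannot by itself give Theorem~\ref{thm:main}.
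\end{remark}

By the Schwarz--Christoffel formula, $X$ is a cyclic cover of degree $\ell$ of the line, branched at four real points. The lattice property forces its Jacobian to have an additional endomorphism. The first step of the proof is the following proposition, in the notation of \S\ref{sec:notation}.

\begin{proposition}\label{prop:modulus}
Let $(\ell,a,z)$ be a CM triple with $z$ real and $\ell$ sufficiently large. After a M\"obius transformation and a renumbering, one of the following holds.
\begin{itemize}
\item[{\bf (H)}] The branch points are $0,1,\infty,-1$, and the exponents at $\pm1$ agree modulo $\ell$.
\item[{\bf (P)}] The branch points are $-2,\frac{1-\sqrt5}2,\frac{1+\sqrt5}2,\infty$, and the exponents are proportional to $(1,2,2,-5)$ modulo $\ell$.
\end{itemize}
\end{proposition}

This is proved in \S\ref{sec:modulus}. The argument works at an auxiliary prime $p$, fixed while $\ell\to\infty$, and it has three parts.
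\begin{itemize}
\item We show that $z$ stays away from the cusps and has ramification index at most $2$ at $p$ (\S\ref{sec:periods}).
\item The additional endomorphism makes certain matrix coefficients of Frobenius vanish. These are obstructions of the kind used by Dwork--Ogus \cite{DO} and Moonen \cite{Mn}. They are $p$-adic analytic in the exponents, an instance of Dwork's Boyarsky principle \cite{Dw}. The Galois conjugates of the exponents become dense, so the vanishing holds identically (\S\ref{sec:families}).
\item The resulting identity makes a contiguity relation reducible, a condition familiar from the theory of special values of ${}_2F_1$ \cite{Eb,BF}. We solve it using permutation groups (\S\ref{sec:modulus}).
\end{itemize}
In cases (H) and (P) we then determine the angles. We use the criterion of \cite{MW}, extended to differentials of the third kind by means of M\"oller's torsion theorem. One family survives this criterion, and we exclude it by comparing two cylinders, as was done for other families in \cite{LNZ}.

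\section{Notation and set up}\label{sec:notation}

\subsection{Cyclic covers}
Let $a=(a_1,\dots,a_4)$ be integers prime to $\ell$ whose sum is divisible by $\ell$; only their classes modulo $\ell$ matter. For $z\neq0,1$ put $(z_1,\dots,z_4)=(0,1,z,\infty)$, and let $C_z$ be the smooth projective curve
\[
y^\ell=x^{a_1}(x-1)^{a_2}(x-z)^{a_3}.
\]
We have $H^1_{\rm dR}(C_z)=\bigoplus_{s\in\FF_\ell^\times}H_s$, where $H_s$ has dimension $2$ and is represented by forms $y^{-s}f(x)\,dx$. The cup product $\langle\,,\,\rangle$ pairs $H_s$ with $H_{-s}$.

For $\gamma\in sa/\ell+\ZZ^4$, the expression $P^\gamma=\prod_{i\leq3}(x-z_i)^{\gamma_i}$ denotes the function $y^s\prod_{i\le3}(x-z_i)^{\gamma_i-sa_i/\ell}$. If $\alpha\in sa/\ell+\ZZ^4$ and $\sum\alpha_i=2$, we put
\[
\omega_\alpha=P^{-\alpha}dx .
\]
This form has order $\ell(1-\alpha_i)-1$ above $z_i$ and has no residues. We call such forms \emph{monomial}.

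Write $\{\cdot\}$ for the fractional part and put $\alpha(s)=(\{sa_i/\ell\})_i$. The space $\Fil H_s$ of holomorphic forms consists of the $P^{-\alpha(s)}f(x)\,dx$ with $f$ a polynomial of degree at most $\sum_i\alpha_i(s)-2$. Put
\[
\Sigma=\Big\{s\in\FF_\ell^\times:\ \sum_i\alpha_i(s)=2\Big\}.
\]
For $s\in\Sigma$, the line $\Fil H_s$ is spanned by $\omega_{\alpha(s)}$, and it is the annihilator of $\omega_{1-\alpha(s)}$. Let $\nabla$ be the Gauss--Manin derivative in $z$, so that $\nabla\omega_\alpha=\alpha_3\omega_\alpha/(x-z)$.

\begin{lemma}\label{lem:KS}
We have $\langle\omega_\alpha,\omega_{1-\alpha}\rangle=0$ and $\langle\nabla\omega_\alpha,\omega_{1-\alpha}\rangle=\pm\ell/z(z-1)$. The classes of $\omega_\alpha$ and $\omega_\alpha/(x-z)$ form a basis of $H_s$.
\end{lemma}

\begin{proof}
The cup product is the sum of the residues of a local primitive of the first form times the second form. A pole occurs only for $\nabla\omega_\alpha$, at the point above $z$, and its residue is as stated. Exchanging $\alpha$ and $1-\alpha$ shows that the class of $\omega_\alpha$ is nonzero. The last assertion follows.
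\end{proof}

Euler's integral shows that the periods of $\omega_\alpha$ satisfy the hypergeometric equation with solutions $F_1$ and $z^\lambda F_2$, where $\lambda=1-\alpha_1-\alpha_3$ and
\begin{equation}\label{eq:F12}
F_1={}_2F_1(\alpha_3,1-\alpha_4;1-\lambda;z),\qquad F_2={}_2F_1(1-\alpha_1,\alpha_2;1+\lambda;z).
\end{equation}
Its normal form is $Y''=QY$, where, with $\lambda_i=1-\alpha_i-\alpha_3$,
\begin{equation}\label{eq:Q}
4z^2(z-1)^2Q=(\lambda_1^2-1)(1-z)+(\lambda_2^2-1)z+(\lambda_4^2-1)z(z-1).
\end{equation}

The field $E=\QQ(\mu_\ell)$ acts on the Jacobian of $C_z$ up to isogeny, and $H^1(C_z,\QQ)$ has dimension $2$ over $E$.

\begin{defn}
We call $(\ell,a,z)$ a \emph{CM triple} if the centralizer of $E$ in ${\rm End}({\rm Jac}\,C_z)\otimes\QQ$ is larger than $E$.
\end{defn}

The centralizer is a semisimple subalgebra of $M_2(E)$. For a CM triple it therefore contains an element $u$ such that $E[u]$ is an \'etale quadratic $E$-algebra. The Jacobian then has complex multiplication. Hence $z$ is algebraic, and the Jacobian has potentially good reduction everywhere \cite{ST}.

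\subsection{The limiting torus}\label{subsec:torus}
Until the end of \S\ref{sec:modulus} we fix a sequence of CM triples $(\ell,a,z)$ with $\ell\to\infty$. We suppress the index, and ``eventually'' refers to this sequence.

After passing to a subsequence, each $c\in\ZZ^4$ eventually satisfies $c\cdot a\equiv0\pmod\ell$, or eventually fails it. The vectors of the first kind form a saturated subgroup, because $\ell$ is prime and tends to infinity. Let $\Lambda_0\subset\ZZ^4$ be its orthogonal complement and put $V=\Lambda_0\otimes\RR$. The coordinates sum to zero on $V$, and none of them vanishes identically. Eventually we may take $a\in\Lambda_0$, and we put $\Lambda=\Lambda_0+\ZZ a/\ell$. By Weyl's criterion, $\Lambda/\Lambda_0$ equidistributes in $V/\Lambda_0$.

Fix a primitive vector $k\in\Lambda_0$ with all $k_i\neq0$. If $\dim V\geq2$, we also require that $k_i=k_j$ only when this relation holds on all of $V$, and that $k$ is not a permutation of $\pm(1,1,1,-3)$ or $\pm(1,2,2,-5)$.

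Changing the sign of $k$ if necessary, we may assume that one or two of its coordinates are negative. If two are, then $\sum\{tk_i\}=2$ for small $t>0$. If only $k_j$ is, this equality holds for $t$ slightly larger than $1/|k_j|$. So there are an open interval $I$ and a vector $\alpha^0\in\ZZ^4$ of sum $2$ such that $Ik$ lies in the bounded open set
\[
\Omega=\{\bv\in V:\ \alpha^0+\bv\in(0,1)^4\}.
\]
For $\bv\in\Omega\cap\Lambda$ we have $\alpha^0+\bv=\alpha(s)$ for some $s\in\Sigma$.

\subsection{The auxiliary prime}
We fix a prime $p\equiv1\pmod 3$, larger than all $|k_i|$ and than a suitable absolute constant, with the following two properties.
\begin{itemize}
\item[{\bf (A1)}] There are three consecutive integers $j$ with $(\Omega+jk)/p\subset\Omega$.
\item[{\bf (A2)}] Eventually, more than $\ell/\sqrt p$ elements $s$ satisfy $s,ps,p^2s\in\Sigma$.
\end{itemize}
Every large $p$ will do. For (A1), take $j/p$ near the midpoint of $I$. For (A2), approximate $\Omega$ by cells of the lattice $p^{-1}\Lambda_0$. This shows that the set of $\bv\in V/\Lambda_0$ with $\bv,p\bv,p^2\bv\in\Omega$ has measure tending to ${\rm vol}(\Omega)^3$ as $p\to\infty$.

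The covering radius of $\Lambda$ tends to zero, and $\Lambda\otimes\ZZ_p=\Lambda_0\otimes\ZZ_p$. Applying this to the cosets of $p^M\Lambda$ gives a third property.
\begin{itemize}
\item[{\bf (A3)}] For fixed $M$ and a fixed nonempty open set $U\subset\Omega$, eventually $U\cap\Lambda$ meets every class of $\Lambda_0\otimes\ZZ_p$ modulo $p^M$.
\end{itemize}

Let $\cO$ be the ring of Witt vectors of $\overline\FF_p$. Put $K=\cO[1/p]$, $\varpi=\sqrt p$ and $L=K(\varpi)$; thus $L$ is the only quadratic extension of $K$. Normalize the valuation by $v_p(p)=1$. The valuation of a matrix is the least valuation of an entry. We fix an embedding $\overline\QQ\subset\overline K$, and an automorphism $w$ of $\overline K$ that extends the Frobenius of $K$ and fixes $\varpi$.

\section{Crystalline periods}\label{sec:periods}

\subsection{Hodge lines}
Let $D=\bigoplus D_s$ be the first crystalline cohomology, over $\cO$, of the good reduction of ${\rm Jac}\,C_z$. Berthelot--Ogus \cite{BO} give a functorial isomorphism $H^1_{\rm dR}(C_z/\overline K)\cong D\otimes\overline K$. For an abelian scheme over a formal disc, this isomorphism is parallel transport to the centre; the transport converges on the open unit disc \cite{Ka}.

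For $s\in\Sigma$ let $\Pi_s\subset D_s\otimes\overline K$ be the image of $\Fil H_s$. Let $\Fr$ be the $w$-semilinear extension of Frobenius. It maps $D_s$ into $D_{ps}$.

\begin{lemma}\label{lem:three}
Each $\Pi_s$ is defined over $L$. If $s,ps,p^2s\in\Sigma$, then
\[
\Fr\Pi_s=\Pi_{ps},\quad\text{or}\quad\Fr\Pi_{ps}=\Pi_{p^2s},\quad\text{or}\quad\Fr^2\Pi_s=\Pi_{p^2s}.
\]
\end{lemma}

\begin{proof}
The endomorphism $u$ acts $K$-linearly on each $D_s[1/p]$ with two distinct eigenvalues, and it commutes with $\Fr$. The line $\Pi_s$ is an eigenline, so it is defined over $L$. The three lines $\Fr^2\Pi_s$, $\Fr\Pi_{ps}$ and $\Pi_{p^2s}$ are eigenlines in the same plane, so two of them coincide.
\end{proof}

\subsection{The discs around the cusps}

\begin{lemma}\label{lem:dominant}
Suppose that $\ell>p$, $a_1+a_3\not\equiv0\pmod\ell$ and $r=v_p(z)>0$. For all but $O(\ell/p)$ elements $s\in\Sigma$, each series in \eqref{eq:F12}, with $\alpha=\alpha(s)$, has a unique term of least valuation. Its index $n$ satisfies $nr<4$, and $n=0$ if $r\geq1$. The implied constant is absolute.
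\end{lemma}

\begin{proof}
Write the series as ${}_2F_1(A,B;C;z)$. Each $\gamma\in\{A,B,C\}$ lies in $(0,2)$ and is congruent modulo $\ZZ$ to $cs/\ell$, for some $c$ prime to $\ell$ and independent of $s$. Let $\gamma_j$ be the least non-negative residue of $-\gamma$ modulo $p^j$. The positive integer $\ell(\gamma_j+\gamma)/p^j$ determines $s$. Hence at most $\ell(Y+2)/p^j$ values of $s$ have $\gamma_j\leq Y$, and at most $\ell(Y+2)/p^j+1$ have $\gamma_j$ in a given interval of length $Y$.

The $n$th term has valuation $f(n)=nr+\sum_{j\geq1}e_j(n)$, where
\[
e_j(n)=\mathbf 1_{n_j>A_j}+\mathbf 1_{n_j>B_j}-\mathbf 1_{n_j>C_j}
\]
and $n_j$ is the least non-negative residue of $n$ modulo $p^j$. Let $J\geq0$ be minimal with $p^Jr\geq1$, and put $q=p^{J-1}$ if $J\geq1$. After discarding $O(\ell/p)$ values of $s$, we may assume:
\begin{itemize}
\item $\gamma_jr>4+j-J$ for all $j>J$ and all three parameters $\gamma$;
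\item if $J\geq1$, then $|C_J-d/r|>q$ for $d=1,2,3$.
\end{itemize}

Let $\mu$ be the minimum of $\sum_{j<J}e_j$. By periodicity it is attained at some $n_0$ with $n_0r<1$, and then $f(n_0)<\mu+3$. If $e_j(n)\neq0$ for some $j>J$, the largest such $j$ gives
\[
f(n)>\mu-(j-J+1)+(4+j-J)=\mu+3.
\]
So a minimizer $n$ of $f$ has $e_j(n)=0$ for all $j>J$. If $J=0$ this gives $n=0$.

Let $J\geq1$. Then $nr<4$, so $e_j$ vanishes on $[0,n]$ for $j>J$. Comparison with $n-p^J$ shows that $n<p^J$. Comparison with $n-q$ shows that $n$ lies in $[0,q)$ or in $(C_J,C_J+q]$. Two distinct minimizers would differ by $d/r>q$ with $d\in\{1,2,3\}$. There would be one in each interval, and so $|C_J-d/r|\leq q$, which we have excluded.
\end{proof}

\begin{proposition}\label{prop:cusp}
Eventually $z$ and $1-z$ are $p$-adic units.
\end{proposition}

\begin{proof}
Suppose not. After renumbering the branch points, which does not change $\Sigma$, we have $r=v_p(z)>0$. Put $z=\tau^\ell$, and normalize the stable four-pointed line over $\cO[[\tau]]$ in the cover. By Abhyankar's lemma the result is a nodal curve whose special fibre has two components. If $a_1+a_3\equiv0$, they meet in $\ell$ points, which contradicts potentially good reduction of the Jacobian. So $a_1+a_3\not\equiv0$. The components then meet once, and the Jacobian is an abelian scheme over $\cO[[\tau]]$.

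The action $\tau\mapsto\zeta\tau$ of $\mu_\ell$ extends to this abelian scheme, as the base is normal. It therefore acts on $D$, commuting with Frobenius. For $s\in\Sigma$ choose an eigenbasis $e_1,e_2$ of $D_s$ and extend it to horizontal sections. The coordinates of $\omega=\omega_{\alpha(s)}$ are independent solutions of the hypergeometric equation and are eigenfunctions for $\mu_\ell$. The solutions $F_1$ and $\tau^{\ell\lambda}F_2$ have distinct characters. Hence so do $e_1$ and $e_2$, and after reordering
\[
\omega=c_1F_1e_1+c_2\tau^{\ell\lambda}F_2e_2 .
\]
By Lemma~\ref{lem:KS}, $\omega$ and $\omega\wedge\nabla\omega$ generate the Hodge bundle and the determinant over $\cO[[\tau]][1/\tau]$. The units of this ring are powers of $\tau$ times units of $\cO[[\tau]]$. The terms of lowest order thus show that one of the $c_i$ is a unit and that $c_1c_2\lambda$ is a unit. So both $c_i$ are units if $p\nmid\ell\lambda$. This excludes at most $2\ell/p$ values of $s$, since the integer $\ell\lambda\in(-\ell,\ell)$ is nonzero and determines $s$.

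Let $\kappa_s$ be the valuation of the slope of $\Pi_s$ in the basis $e_1,e_2$. By Lemma~\ref{lem:dominant}, outside a set of $O(\ell/p)$ elements we have
\[
\kappa_s=\mu_sr+\nu_s,\qquad \nu_s\in\ZZ,\qquad\mu_s\equiv-s(a_1+a_3)/\ell\pmod\ZZ.
\]
Here $|\mu_sr|<5$ if $r<1$, and $\nu_s=0$ if $r\geq1$.

Suppose that $s,ps,p^2s$ lie in $\Sigma$ and outside this set. Frobenius maps each $e_i$ to one of the chosen basis vectors times a scalar of valuation $0$ or $1$. By Lemma~\ref{lem:three}, there are $0\leq i<j\leq2$ and a sign such that $\kappa_{p^js}\pm\kappa_{p^is}$ is an integer of absolute value at most $2$. For either range of $r$, it follows that $(\mu_{p^js}\pm\mu_{p^is})r$ is an integer of absolute value less than $10$. When $\ell>2p^2$, this integer, the sign and $(i,j)$ determine $s$.

Thus only $O(\ell/p)+O(1)$ elements $s$ satisfy $s,ps,p^2s\in\Sigma$, with absolute constants. This contradicts (A2).
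\end{proof}

\subsection{The other residue discs}
Let $R$ be the $p$-adic completion of $\ZZ_p[z,1/z(1-z)]$, with $z$ a variable. The $H_s$ are free $R$-modules with connection. For $s\in\Sigma$ we use the basis $(\omega,\nabla\omega)$ with $\omega=\omega_{\alpha(s)}$, and for other $s$ we use any basis.

Frobenius gives horizontal maps $H_s(z^p)\to H_{ps}(z)$. By Mazur's theorem \cite{Ma}, their matrices have the form
\begin{equation}\label{eq:mazur}
\Psi\cdot{\rm diag}(p,1)\ \text{ if }s\in\Sigma,\qquad \Psi\text{ or }p\Psi\ \text{ if }s\notin\Sigma,\qquad\Psi\in{\rm GL}_2(R).
\end{equation}

Let $z\neq z'$ lie in one residue disc of $R$. Put $\Delta=z'-z$ and $\delta=v_p(\Delta)$. Let $T=\sum T^{(n)}\Delta^n$ be the matrix of parallel transport on $H_s$ from $z$ to $z'$, and let $b$ be its lower left entry. For $s\in\Sigma$, transport preserves the Hodge line if and only if $b=0$. We have $v_p(T^{(n)})\geq-v_p(n!)$, and hence
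\begin{equation}\label{eq:taylor}
v_p(T-1)\geq\delta\ \text{ if }\delta\geq\tfrac1{p-1},\qquad v_p(b)=\delta\ \text{ if }\delta>\tfrac1{p-1}\text{ and }s\in\Sigma.
\end{equation}

\begin{lemma}\label{lem:critical}
Eventually the following holds for all $z,z'$ with $\frac1{2p}\leq\delta\leq\frac1{p-1}$. There is an $s\in\Sigma$ with $v_p(b)=p\delta-1<v_p(T)+\frac12$.
\end{lemma}

\begin{proof}
By \eqref{eq:mazur} and \eqref{eq:taylor}, we have $v_p(T)\geq-1$ on the disc $v_p(\Delta)>1/p(p-1)$. Therefore $v_p(T^{(n)})\geq-1-n/p(p-1)$. Use this bound for $n\geq2p$ and the factorial bound for $n<2p$. In the given range of $\delta$, all terms with $n\neq0,1,p$ then have valuation greater than $p\delta-1$. In particular $v_p(T)\geq\min(0,p\delta-1)$, which gives the asserted inequality.

Up to sign and binomial series with exponents in $\ZZ_p$, which are units on the disc, $b$ is the solution $Y=\sum c_n\Delta^n/n!$ of $Y''=QY$ with $c_0=0$ and $c_1=1$. The same bounds apply to $Y$. So it suffices to find $s$ such that
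\[
\Delta+c_p\Delta^p/p!
\]
has valuation $p\delta-1$. For this it is enough that the reduction of $c_p$ takes two values as $s$ varies. By (A3), it is enough that it be non-constant on the points $\alpha=\alpha^0+tk$, $t\in\FF_p$.

Now $c_p$ is a universal integral polynomial in $Q(z),Q'(z),\dots$, homogeneous of weight $p-1$ if $Q^{(j)}$ has weight $j+2$. The equations $Y''=Y$ and $Y''=\Delta Y$ show that $Q^{(p-1)/2}$ has coefficient $1$ and that $(Q')^{(p-1)/3}$ has coefficient $2\cdot5\cdots(p-2)$. Each $Q^{(j)}$ has degree at most $2$ in $t$. The coefficient of $t^2$ on the right of \eqref{eq:Q} is a polynomial $N(z)$ of degree at most $2$, with discriminant $16k_1k_2k_3k_4$. It thus has no multiple root modulo $p$.

If $N(z)$ is a unit, the reduction of $c_p$ has degree exactly $p-1$ in $t$. Otherwise the reduction of $Q(z)$ has degree at most $1$ and that of $Q'(z)$ has degree $2$, so the reduction of $c_p$ has degree exactly $2(p-1)/3$. A polynomial of degree between $1$ and $p-1$ is not constant on $\FF_p$.
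\end{proof}

\begin{proposition}\label{prop:unram}
Eventually $z\in L$.
\end{proposition}

\begin{proof}
Otherwise $z$ has a conjugate $z'\neq z$ over $L$. The two points lie in one residue disc of $R$, by Proposition~\ref{prop:cusp}. Transport to the Teichm\"uller point is given by power series over $K$, and $\Pi_s$ is defined over $L$. So transport from $z$ to $z'$ preserves the Hodge line for every $s\in\Sigma$.

Put $x_j=z^{p^j}$, $x'_j=z'^{p^j}$ and $\delta_j=v_p(x'_j-x_j)$. Let $J$ be minimal with $\delta_J\geq\frac1{p-1}$. Then $\delta_j=p^j\delta_0$ for $j\leq J$. Given $s$, put $s_j=p^{-j}s$, let $T_j$ be the transport on $H_{s_j}$ from $x_j$ to $x_j'$, and let $b_j$ be its lower left entry. Call $j\leq J$ \emph{active} if $s_j\in\Sigma$ and $v_p(b_j)<v_p(T_j)+\frac12$.

\emph{Step 1: if $s\in\Sigma$, no index is active.} The index $0$ is not active, since $b_0=0$. Suppose that $j>0$ is active, and let $i<j$ be maximal with $s_i\in\Sigma$. It suffices to show that $i$ is active. By \eqref{eq:mazur},
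\[
T_i=\Psi(x_i')\,{\rm diag}(p,1)\,T_j\,{\rm diag}(p,1)^{-1}\,\Psi(x_i)^{-1},\qquad\Psi\in{\rm GL}_2(R).
\]
The product of the three middle factors has lower left entry $b_j/p$. Its other entries have valuation greater than $v_p(b_j/p)+\frac12$. Hence $v_p(T_i)=v_p(b_j/p)$. Up to an error of that larger valuation, $b_i$ is a unit times $h(x'_i)h(x_i)b_j/p$, where $h=\Psi_{22}$.

The zeros of $h$ modulo $p$ are simple, by Igusa's argument for the Hasse invariant. Indeed, the section $\Psi_{12}\omega+h\nabla\omega$ is horizontal modulo $p$, so $h'\equiv-\Psi_{12}\not\equiv0$ at a zero of $h$. The points $x_i$ and $x_i'$ are conjugate, so they differ from their Teichm\"uller point by elements of equal valuation, at most $\delta_i<\frac1{p-1}$. Thus $v_p(h(x'_i)h(x_i))\leq2\delta_i<\frac12$, and $i$ is active.

\emph{Step 2: if $i<J$, $s_i\in\Sigma$ and $s_{i+1},\dots,s_J\notin\Sigma$, then $v_p(b_i)=\delta_i$ and $i$ is active.} Here $s$ is arbitrary. We have $T_i=\Psi(x_i')T_J\Psi(x_i)^{-1}$, where both columns of $\Psi\in{\rm GL}_2(R)$ are horizontal modulo $p$. By \eqref{eq:taylor}, $v_p(T_J-1)>\delta_i$. So $T_i=1-(x_i'-x_i)G$ up to terms of valuation greater than $\delta_i$, where $G$ is the connection matrix. Its lower left entry is $1$, which proves the claim.

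\emph{Step 3.} Steps 1 and 2 show that $s_J\in\Sigma$ for all $s\in\Sigma$. Therefore $p^J\Sigma=\Sigma$.

If $\delta_J=\frac1{p-1}$, Lemma~\ref{lem:critical} provides a value of $s_J$ for which $J$ is active, contrary to Step 1. So $\delta_J>\frac1{p-1}$, and $v_p(b_J)=\delta_J$ by \eqref{eq:taylor}. As $b_0=0$ and $J$ is not active, we get $J\geq1$ and $\delta_J\geq\frac12$.

Lemma~\ref{lem:critical} now applies at the index $J-1$. It gives a value $s_{J-1}\in\Sigma$ for which $J-1$ is active and $v_p(b_{J-1})=p\delta_{J-1}-1<\delta_{J-1}$. By Step 2 we must have $s_J\in\Sigma$. Then $s=p^Js_J\in\Sigma$, which contradicts Step 1.
\end{proof}

\section{Frobenius in $p$-adic families of exponents}\label{sec:families}

\subsection{Interpolation}
Let $\cA$ be the $p$-adic completion of $\cO_L[z,1/z(1-z),d_1,d_2]$, with $z,d_1,d_2$ variables. For $q=p^e$ with $e\in\{1,2\}$, put $z'=z^q+\varpi d_e$. At each $\cO_L$-point of $\cA$, the $q$-power Frobenius of the reduction induces an isomorphism
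\[
\Phi_q:H^1_{\rm dR}(C_{z'}/L)\longrightarrow H^1_{\rm dR}(C_z/L).
\]

\begin{proposition}\label{prop:interp}
Let $m\in\ZZ^4$ satisfy $\sum m_i=2q-2$ and $m_i<q$. There is a restricted power series $B_{q,m}\in\cA\langle\alpha_1,\alpha_2,\alpha_3\rangle$ with the following property. For every prime $\ell\neq p$, every $a$, every $\alpha=\alpha(s)$ with $s\in\Sigma$, and every $\cO_L$-point of $\cA$,
\[
\langle\Phi_q\omega_\alpha,\omega_{1-\beta}\rangle=\pm\ell\,B_{q,m}(\alpha),\qquad\beta=q\alpha-m.
\]
\end{proposition}

The form $\omega_{1-\beta}$ is allowed to have poles. This will let us compare two different values of $m$ at the same $\alpha$.

\begin{proof}
Let $z'_j$ be the branch points of $C_{z'}$. A polynomial $f(x)\equiv x^q\pmod\varpi$ defines a lift of Frobenius
\[
(x,y)\longmapsto\Big(f(x),\ y^q\prod_{j\leq3}\Big(\frac{f(x)-z'_j}{(x-z_j)^q}\Big)^{a_j/\ell}\Big)
\]
wherever the binomial series converge. Let $\phi$ be the lift given by $x^q$. It is defined outside two discs of radius less than $1$ above $z_2$ and $z_3$. For $i=2,3$, let $\phi_i$ be the lift given by $f_i=z_i'+(x-z_i)^q$. For $i=1,4$, put $\phi_i=\phi$. Then $\phi_i$ is defined on the whole residue disc above $z_i$.

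Let $G_i$ be the primitive of $\omega_\alpha$ on the residue disc above $z_i'$ that vanishes at the branch point. The class $\Phi_q\omega_\alpha$ is represented in rigid cohomology by $\phi^*\omega_\alpha$. By Coleman's residue formula \cite{Co}, its cup product with $\omega_{1-\beta}$ is, up to sign, the sum of the residues of $(\phi^*G_i)\,\omega_{1-\beta}$ on the boundary annuli of the four discs.

The form $(\phi_i^*G_i)\,\omega_{1-\beta}$ has order $\ell(q-m_i)-1\geq0$ at the branch point, so it has no residue and may be subtracted. Only $i=2,3$ remain. On those annuli, Taylor's formula gives
\[
\phi^*G_i-\phi_i^*G_i=\sum_{n\geq1}\frac{(x^q-f_i)^n}{n!}\ \phi_i^*\Big(\frac{d^{n-1}P^{-\alpha}}{dx^{n-1}}\Big).
\]
The derivative is $P^{-\alpha}$ times an integral polynomial in $\alpha$ and the $(x-z'_j)^{-1}$. Moreover
\[
\phi_i^*P^{-\alpha}=P^{-q\alpha}\prod_{j\le3}R_{ij}^{-\alpha_j},\qquad R_{ij}=\frac{f_i-z_j'}{(x-z_j)^q}\in1+\varpi\cA[[x-z_i]].
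\]
The factor $P^{-q\alpha}$ cancels against the factor $P^{q\alpha}$ in $\omega_{1-\beta}=P^{q\alpha-m-1}dx$. We have $x^q-f_i\in\varpi\cA[x]$, and $\varpi^n/n!$ is integral and tends to zero. So the residues in $x$ of the terms lie in $\cA\langle\alpha\rangle$ and tend to zero. Their sum is $B_{q,m}$. The factor $\ell$ is the ramification index.
\end{proof}

\subsection{An identity principle}

\begin{lemma}\label{lem:identity}
For each $f\in\cA\langle X_1,\dots,X_d\rangle$ there is an integer $M$ with the following property. If the specialization of $f$ at an $\cO_L$-point of $\cA$ vanishes on a subset of $\ZZ_p^d$ that meets every class modulo $p^M$, then this specialization is zero.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the ideal generated by the coefficients of $f$. By the Artin--Rees lemma, the coefficients tend to zero in the $p$-adic topology of $\mathfrak a$. Let $\mathfrak b\subset\mathfrak a$ be the ideal generated by the values of $f$ on $\ZZ_p^d$. A restricted power series with coefficients in the Banach space $(\mathfrak a/\mathfrak b)[1/p]$ that vanishes on $\ZZ_p^d$ is zero. Hence $p^c\mathfrak a\subset\mathfrak b$ for some $c$.

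Take $M=c+1$. If $x\equiv x'\pmod{p^M}$, then $f(x)-f(x')\in p^M\mathfrak a$. For a point $\xi$ as in the statement, this gives $p^c\xi(\mathfrak a)\subset\xi(\mathfrak b)\subset p^{c+1}\xi(\mathfrak a)$. Therefore $\xi(\mathfrak a)=0$.
\end{proof}

Put $g=P^k$, a rational function of $x$ with divisor $\sum k_i(z_i)$, and put $\eta_0=P^{\alpha^0-1}dx$.

\begin{proposition}\label{prop:dependent}
Eventually the following holds for some $r\in\{1,2\}$. For every large prime $\ell'$ there is a rational number $t$ of denominator $\ell'$ such that the classes of $g^t\eta_0$ and $g^{t+r}\eta_0$ on the curve $y^{\ell'}=g(x)$ are proportional.
\end{proposition}

\begin{proof}
By Propositions~\ref{prop:cusp} and \ref{prop:unram}, there is an $\cO_L$-point of $\cA$ above our $z$ at which $z'=w^e(z)$ for $e=1,2$. At this point, $\Fr^e\Pi_s$ is spanned by $\Phi_{p^e}\omega_{\alpha(s)}$.

Let $i,j$ range over the three integers of (A1). Put $m^{(j)}=(p-1)\alpha^0+jk$ and
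\[
f_j(\bv)=B_{p,m^{(j)}}(\alpha^0+\bv),\qquad f_{ij}(\bv)=B_{p^2,\,pm^{(i)}+m^{(j)}}(\alpha^0+\bv).
\]
Let $U_{ij}=((\Omega+jk)/p+ik)/p$. For $\bv\in U_{ij}$ and $\alpha=\alpha^0+\bv$, the three vectors
\[
\alpha,\qquad p\alpha-m^{(i)},\qquad p^2\alpha-pm^{(i)}-m^{(j)}
\]
lie in $(0,1)^4$ and have sum $2$. This verifies the hypotheses on $m$ in Proposition~\ref{prop:interp}. If also $\bv\in\Lambda$, these vectors are $\alpha(s),\alpha(ps),\alpha(p^2s)$. Lemma~\ref{lem:three} then gives
\[
f_i(\bv)\,f_j(p\bv-ik)\,f_{ij}(\bv)=0 .
\]
By (A3) and Lemma~\ref{lem:identity}, eventually each of these nine products vanishes identically in $\bv$. In each product, one factor then vanishes identically.

Either two of the $f_j$ are zero, or there are $i\neq j$ with $f_i,f_j\neq0$, in which case $f_{ii}=f_{ij}=0$. In both cases we find $q$, $m$ and $r\in\{1,2\}$ such that $B_{q,m}$ and $B_{q,m-rk}$ vanish on the line $\alpha^0+\ZZ_pk$. Here $m\in(q-1)\alpha^0+\ZZ k$.

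Now take $t'\in I$ of denominator $\ell'$, and apply Proposition~\ref{prop:interp} to the curve $y^{\ell'}=g(x)$ with $\alpha=\alpha^0+t'k$. We have $q\alpha-m=\alpha^0+tk$, with $t$ of denominator $\ell'$. The nonzero class $\Phi_q\omega_\alpha$ annihilates both $g^t\eta_0$ and $g^{t+r}\eta_0$. These lie in the dual plane, so they are proportional.
\end{proof}

\section{Proof of Proposition~\ref{prop:modulus}}\label{sec:modulus}

\subsection{Monodromy}
Let $U=\mathbb P^1\smallsetminus\{z_1,\dots,z_4\}$, now over $\CC$. For a finite map $G:U\to\Gm$, let $\cP_G$ be the permutation representation of its monodromy group. The \emph{drop} of a subrepresentation is the sum, over $c\in\Gm$, of the codimension of the invariants of the local monodromy at $c$. The drop is additive, and $\cP_G$ has drop $2$ by the Riemann--Hurwitz formula.

\begin{lemma}\label{lem:drop}
Under the conclusion of Proposition~\ref{prop:dependent}, $\cP_{g^r}$ has an irreducible subrepresentation of drop $1$.
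\end{lemma}

\begin{proof}
Consider the cohomology of $d+t\,dg/g$ on $U$, with $t$ a variable. Reduction of poles expresses every class in terms of two logarithmic ones, with denominators of the form $k_it+n$, $n\in\ZZ$. The determinant of $\eta_0$ and $g^r\eta_0$ is thus a rational function of $t$. It has infinitely many zeros, so it is zero. Also $\eta_0\neq0$ in cohomology, by Lemma~\ref{lem:KS}.

This cohomology over $\CC(t)$ is the Mellin transform of the $\mathcal D$-module $M=(g^r)_+\cO_U$. The coordinate of $\Gm$ acts by $\eta(t)\mapsto g^r\eta(t+r)$, so it preserves the line spanned by $\eta_0$. The preimage of this line in $M$ is a $\mathcal D$-submodule whose Mellin transform has dimension $1$.

By Loeser--Sabbah \cite{LS}, the dimension of the Mellin transform of a holonomic module on $\Gm$ is its Euler characteristic. Under the Riemann--Hilbert correspondence, the submodules of $M$ are the middle extensions of the subrepresentations of $\cP_{g^r}$. Their Euler characteristics are their drops. The lemma follows by semisimplicity.
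\end{proof}

\begin{lemma}\label{lem:groups}
Under the same hypothesis, one of the following holds.
\begin{itemize}
\item[i)] A M\"obius transformation permutes the $z_i$ by a transposition or a $3$-cycle that preserves $k$.
\item[ii)] After a M\"obius transformation, $g^{\pm1}$ is a constant multiple of
\[
(x+2)(x^2-x-1)^2=x^5-5x^3+5x+2.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $d=\deg g$ and let $\Gamma\subset S_d$ be the monodromy group of $g$. Since $k$ is primitive, $g$ is not a proper power. A constituent of $\cP_g$ of drop $0$ is a character of $\pi_1(\Gm)$ that becomes trivial on $U$, so it is the trivial one.

Suppose first that $\Gamma$ is imprimitive, so that $g=g_1\circ g_2$ with both degrees greater than $1$. As $g$ is not a power, $g_1$ ramifies above $\Gm$. The total ramification of $g$ on $U$ is $2$. Hence $\deg g_2=2$ and $g_2$ is unramified on $U$. Its deck involution fixes two of the $z_i$ and exchanges the others, which gives (i).

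Suppose next that $\Gamma$ is primitive but not $2$-transitive. A local monodromy above $\Gm$ is a transposition, a $3$-cycle or a double transposition. By Jordan's theorems, a primitive group containing such an element contains $A_d$, provided $d\geq9$ in the last case \cite[\S3.3]{DM}. So $d\leq8$. In these degrees the primitive groups that are not $2$-transitive are proper subgroups of ${\rm AGL}_1(\FF_d)$, with $d=3,5,7$. Their nontrivial elements fix at most one point, so $d\neq7$.

If $d=3$, then $g$ is cyclic and (i) holds. If $d=5$, then $\Gamma$ is dihedral and the cycle types are $(2,2,1)$, $(2,2,1)$ and $(5)$. The last type lies above $0$ or $\infty$, because these two fibres have four points in all. This is the Chebyshev cover, and (ii) holds.

Finally suppose that $\Gamma$ is $2$-transitive. Then $\cP_g=\mathbf 1\oplus\cP'$ with $\cP'$ irreducible of drop $2$. By Lemma~\ref{lem:drop}, we have $r=2$, and the induction of $\cP'$ along the squaring map is reducible. Hence $\cP'\cong[-1]^*\cP'$. So $g$ has two simple critical values $\pm c$ in $\Gm$, and $\Gamma=S_d$.

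The monodromy homomorphisms of $g$ and $-g$ have the same permutation character. They therefore differ by an automorphism of $S_d$ that preserves transpositions, and such an automorphism is inner. Thus $g\circ\iota=-g$ for a M\"obius transformation $\iota\neq1$. It permutes the $z_i$ and preserves $k$. It is not a $4$-cycle, since $\sum k_i=0$. If it were a double transposition, $k$ would be a permutation of $(1,1,-1,-1)$ and $\iota$ would be the deck involution of $g$, which is absurd. So (i) holds.
\end{proof}

\subsection{End of the proof}
If Proposition~\ref{prop:modulus} were false, there would be a sequence of counterexamples with $\ell\to\infty$, and Lemma~\ref{lem:groups} would eventually apply to it. A $3$-cycle forces $z=e^{\pm\pi i/3}$, which is not real.

A transposition $(i\,j)$ gives $k_i=k_j$. By the choice of $k$ in \S\ref{subsec:torus}, this relation holds on $V$, so $a_i\equiv a_j$. This is case (H). In case (ii), the choice of $k$ forces $\dim V=1$, so $a$ is a multiple of $k$. This is case (P). Either way we have a contradiction. \qed

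\section{Application to billiards: proof of Theorem~\ref{thm:main}}\label{sec:billiards}

\subsection{Consequences of the lattice property}
By the Schwarz--Christoffel formula, the unfolding of $\cQ$ is $X=C_z$ with $z$ real and $a_i\equiv-\ell\theta_i$. Up to a scalar, $\omega=\omega_{1-\theta}\in H_1$. This form vanishes to order $\ell\theta_i-1$ above $z_i$. Let $Z$ be its set of zeros.

\begin{theorem}[M\"oller \cite{Mo1,Mo2}]\label{thm:moller}
Let $(X,\omega)$ be a lattice surface with trace field $F$. Then $F$ is totally real. There is a subspace $W\subset H^1(X,\QQ)$, of dimension $2$ over $F$, with $\omega\in W_\CC$, on which the affine group acts $F$-linearly. At every point of the Teichm\"uller disc, $W$ is a Hodge substructure on which $F$ acts by Hodge endomorphisms. Differences of points of $Z$ are torsion in the corresponding factor of the Jacobian.
\end{theorem}

Assume from now on that $\cQ$ is a lattice polygon. The deck group $\mu_\ell$ acts by affine maps, so $W$ is stable under $E$.

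\begin{lemma}\label{lem:CM}
The triple $(\ell,a,z)$ is a CM triple.
\end{lemma}

\begin{proof}
If $W\neq H^1(X,\QQ)$, the projector onto $W$ centralizes $E$ and does not lie in $E$. Otherwise $F$ is a totally real field of degree $\ell-1$ that centralizes $E$, and it cannot be contained in $E$.
\end{proof}

\begin{lemma}\label{lem:variation}
Let $s\not\equiv0,1\pmod\ell$ and $\eta\in W_\CC\cap\Fil H_s$. Let $\eta'\in y^{s-2}\CC(x)\,dx$ be holomorphic except for at most simple poles on $Z$. Then the class of $\eta\eta'/\omega$ in $H_1$ satisfies $\langle\eta\eta'/\omega,\overline\omega\rangle=0$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is an eigenform for $F$. Extend it to a holomorphic family of eigenforms along the Teichm\"uller disc. By the torsion statement, relative periods of forms in $W_\CC$ are fixed rational combinations of absolute periods. So the class of the family in $H^1(X,Z;\CC)$ stays in the plane spanned by $\eta$ and $\overline\eta$. This plane pairs to zero with $\eta'\in H^1(X\smallsetminus Z,\CC)$, by $\mu_\ell$-equivariance, since $2$ and $2-2s$ are nonzero modulo $\ell$.

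The disc has Beltrami differential $\overline\omega/\omega$. By Rauch's variational formula, the derivative of the class pairs with $\eta'$ to a nonzero constant times $\int_X\eta\eta'\,\overline\omega/\omega$. Hence this integral vanishes.

The form $\eta\eta'/\omega$ has poles only at fixed points of $\mu_\ell$ and has a nontrivial character, so it has no residues. By Stokes' theorem, the integral is a nonzero constant times its cup product with $\overline\omega$. Indeed, the boundary terms are sums of integrals of $\xi^i\,\overline\xi{}^{\,j}d\overline\xi$ over small circles, with $j\geq0$. These vanish unless $i=j+1$, and then they tend to zero.
\end{proof}

Suppose that, for infinitely many $\ell$, there is a lattice quadrilateral not listed in Theorem~\ref{thm:main}. We work along this sequence and pass to subsequences freely. By Lemma~\ref{lem:CM} and Proposition~\ref{prop:modulus}, we are in case (H) or (P).

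Eventually $\Sigma\neq\emptyset$, by (A2). The centralizer $\mathcal Z$ of $E$ preserves the line $\Fil H_s$ for $s\in\Sigma$, so it is not $M_2(E)$. Therefore $\dim_E\mathcal Z=2$.

\subsection{Case (P)}
The substitution $x=u+u^{-1}$ turns $x^5-5x^3+5x+2$ into $u^5+u^{-5}+2$. So $X$ has a double cover with an action of the dihedral group of order $10$. This action commutes with $\mu_\ell$, and its quotient is rational. If $\rho$ is a rotation of order $5$, then $\rho+\rho^{-1}$ acts on $H^1(X,\QQ)$ as a root of $T^2+T-1$. Hence $\mathcal Z=E(\sqrt5)$ is a field, and $W=H^1(X,\QQ)$.

Suppose that $s\neq1$ and $\dim\Fil H_s=2$. Then no monomial form $\eta'$ satisfies the hypothesis of Lemma~\ref{lem:variation}. Indeed, by Lemma~\ref{lem:KS} the classes $\eta\eta'/\omega$ would span $H_1$, whereas $\langle\omega,\overline\omega\rangle\neq0$. The same applies, for $s=2$, to a logarithmic form in $x$ with poles at two of the $z_i$. Consequently $\Fil H_{2-s}=0$ if $s\neq2$, and $|Z|\leq1$ if $s=2$.

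Write $\theta\equiv t_0(1,2,2,-5)$ modulo $\ZZ^4$, with $t_0\in\frac1\ell\ZZ/\ZZ$. We have $\dim\Fil H_s=3-\sum\{s\theta_i\}$. This equals $2$ exactly when
\[
st_0\in S=\left(0,\tfrac15\right)\cup\left(\tfrac12,\tfrac35\right).
\]
The condition $\Fil H_{2-s}=0$ means that $(s-2)t_0\in S$. So translation by $-2t_0$ moves no point of $S\cap\frac1\ell\ZZ$ out of $S$, except possibly $t_0$ and $2t_0$.

Write $2t_0\equiv b/\ell$ with $0<|b|<\ell/2$. The two arcs of $S$ have different lengths, so $b/\ell\to0$. Exactly $2|b|$ points then leave $S$. Hence $|b|=1$ and $2t_0\in S$, so $b=1$ and $t_0=(\ell+1)/2\ell$. Thus $\dim\Fil H_2=2$. But $\ell\theta_1\equiv(\ell+1)/2$ and $\ell\theta_4\equiv(\ell-5)/2$ modulo $\ell$, so $|Z|\geq2$. This contradiction excludes case (P).

\subsection{Case (H)}
The map $x\mapsto-x$ lifts to an involution $\iota$ of $X$ that commutes with $\mu_\ell$. Each of its eigenspaces in $H_s$ is the cohomology of a rank one local system on the thrice-punctured $\xi$-line, where $\xi=x^2$, and so has dimension $1$. Hence $\mathcal Z=E[\iota]\cong E\times E$. This algebra contains no totally real field of degree $\ell-1$, so $W$ is an eigenspace of $\iota$.

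In particular the divisor of $\omega$ is $\iota$-invariant, and the angles at $\pm1$ are equal. Thus $\cQ$ is the union of a triangle and its mirror image. Write the angles of the triangle as $\pi n_i/2\ell$, where $i=1,2$ are the vertices on the axis. Then
\[
(\ell\theta_i)_i=(n_1,\ n_3/2,\ n_2,\ n_3/2),\qquad n_1+n_2+n_3=2\ell .
\]
Let $e_i\in\{0,1\}$ be the parity of $n_i$, so that $e_1=e_2=:e$ and $e_3=0$. Let $b_i\neq0$ be the least absolute residue of $n_i$ modulo $\ell$.

For odd $s=\ell+2j$ with $\ell\nmid j$, the line $W_\CC\cap H_s$ is spanned by
\[
\eta_s=\xi^{\{sn_1/2\ell\}-1}(1-\xi)^{\{sn_3/2\ell\}-1}d\xi .
\]
This line is holomorphic exactly when $h(j/\ell)=1$, where
\[
h(Y)=2-\sum_{i=1}^3\{b_iY+e_i/2\}.
\]
At these points $h\in\{0,1\}$ and $h(-Y)=1-h(Y)$.

A form $\xi^{A-1}(1-\xi)^{C-1}d\xi$ with $A,C,A+C\notin\ZZ$ has a nonzero class, because its Pochhammer period is nonzero. Thus $\eta_s\eta_{2-s}/\omega$ is cohomologous to a nonzero multiple of $\omega$. By Lemma~\ref{lem:variation}, $\eta_s$ and $\eta_{2-s}$ are not both holomorphic unless $s\equiv1\pmod\ell$. In other words:
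\begin{equation}\label{eq:ascent}
\text{for }2\leq j\leq\ell-1,\quad h\left(\tfrac{j-1}\ell\right)<h\left(\tfrac j\ell\right)\ \text{ if and only if }\ j=\tfrac{\ell+1}2.
\end{equation}

\begin{lemma}\label{lem:fourier}
After passing to a subsequence and possibly exchanging the indices $1$ and $2$, one of the following holds.
\begin{itemize}
\item[a)] The $b_i$ are independent of $\ell$, and their sum is zero.
\item[b)] We have $e=1$ and $b_1=b_3$, the integer $b_2$ is independent of $\ell$, and $h(j/\ell)=1$ exactly when $\{b_2j/\ell\}>\frac12$, for $\ell\nmid j$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:ascent}, $j\mapsto h(j/\ell)$ has bounded variation on $\ZZ/\ell$. Its normalized Fourier coefficient at $m$ is therefore $O(1/|m|)$ for $0<|m|<\ell/2$. Let $r$ be the least absolute residue of $m/b_i$ modulo $\ell$. The coefficient of $\{b_ij/\ell+e_i/2\}$ at $m$ is $O(1/|r|)$, and it tends to $(-1)^{e_ir}\sqrt{-1}/2\pi r$ if $r$ is fixed.

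We may assume that the least absolute residue of each $b_i/b_j$ is either constant or tends to infinity in absolute value. In the first case say that $b_j$ precedes $b_i$. Note that $b_i\neq-b_j$, since the third residue is nonzero. If $b_i$ is minimal for this relation, the coefficient of $h$ at $m=b_i$ tends to a nonzero constant times $\sum_{b_j=b_i}(-1)^{e_j}$. This sum is nonzero unless $e=1$ and $b_3\in\{b_1,b_2\}$. Outside that case the minimal $b_i$ are bounded, hence all are, and (a) holds.

If $e=1$ and $b_1=b_3$, the identity $\{Y\}+\{Y+\frac12\}=\{2Y\}+\frac12$ gives the description of $h$ in (b). The Fourier coefficient at $b_2$ then has a nonzero limit, so $b_2$ is bounded.
\end{proof}

In both cases the values $h(j/\ell)$ are those of a fixed step function on $\RR/\ZZ$, which we again call $h$. By \eqref{eq:ascent} it jumps upward at $\frac12$, and nowhere else except possibly at $0$. In case (a), if two of the three summands jump at the same point then all three do, since their arguments add up to an integer.

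\subsubsection{Suppose that $h(0^+)=1$}
Then $\eta_{\ell+2}$ is holomorphic. If $e=0$, the points above $x=0,\infty$ lie in $Z$, and we take $\eta'=dx/x$. If $e=1$ and $n_3>2$, the points above $x=\pm1$ lie in $Z$, and we take $\eta'=dx/(1-x^2)$. In both situations $\eta_{\ell+2}\eta'/\omega$ is again cohomologous to a nonzero multiple of $\omega$, which contradicts Lemma~\ref{lem:variation}.

Hence $e=1$ and $n_3=b_3=2$, so that (a) holds in any case. The third summand jumps only on $\frac12\ZZ$. If $b_i\geq2$ for $i=1$ or $2$, then $h$ would jump upward at $1/2b_i$. So $\{b_1,b_2\}=\{1,-3\}$ or $b_1=b_2=-1$. The latter would give $n_1=n_2=2\ell-1$, which is impossible. Therefore $\{n_1,n_2\}=\{1,2\ell-3\}$, and $\cQ$ is the dart of Theorem~\ref{thm:main}.

\subsubsection{Suppose that $h(0^+)=0$}
Then $h$ is the indicator function of $(\frac12,1)$.

In case (a), the $b_i$ are coprime because $h$ has no smaller period. All three summands can thus jump together only on $\frac12\ZZ$, and so none of them jumps elsewhere. If $e=0$, this gives $|b_i|\leq2$, and $h(0^+)=0$ makes $(b_i)$ a permutation of $(-1,-1,2)$. Then $(n_i)$ is a permutation of $(\ell-1,\ell-1,2)$, and $\cQ$ is the rhombus or the kite. If $e=1$, we get $(b_i)=(1,1,-2)$ and $(n_i)=(1,1,2\ell-2)$, which is the rhombus.

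In case (b), we get $b_2=1$. Then $n_2=1$ and $\{n_1,n_3\}=\{\frac{\ell-1}2,\frac{3\ell-1}2\}$. Since $e=1$, the unfolding of $\cQ$ is that of the triangle. The next lemma excludes it.

\begin{lemma}
Put $\varepsilon=\pi/2\ell$ and $\gamma=\pi/4-\varepsilon/2$. For large $\ell$, the triangle with angles $\varepsilon,\gamma,\gamma+\pi/2$ is not a lattice polygon.
\end{lemma}

\begin{proof}
The unfolding is a star formed by $4\ell$ copies of the triangle around the vertex of angle $\varepsilon$. Place its inner vertices at $A_k=e^{\sqrt{-1}(\gamma+2k\varepsilon)}$, and let $B_k$ be the outer vertex between $A_k$ and $A_{k+1}$. The $A_k$ are singular points of the surface. The edge $A_0B_0$ is vertical, and the star is symmetric about the imaginary axis. The edge $A_kB_k$ is glued by a translation to the mirror image of $A_{-k}B_{-k}$. The vector $B_k-A_{k+1}$ has argument $(2k+1)\varepsilon$, so $B_k$ is higher than $A_{k+1}$ for $k=0,1$ and lower for $k=-1$.

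It follows that the horizontal strip between the heights of $A_0$ and $A_1$ closes up to a cylinder. Its height is $2\sin\varepsilon\cos(\gamma+\varepsilon)$ and its circumference is $2\cos\gamma$. The strip between $A_1$ and $A_2$, together with the strip of the same height just above $A_{-1}$, forms a second cylinder. Its height is $2\sin\varepsilon\cos(\gamma+3\varepsilon)$ and its circumference is $4\cos\gamma\cos2\varepsilon$. Both cylinders are maximal, since each boundary contains some $A_k$.

With $\sigma=\sin\varepsilon$, the ratio of their moduli is
\[
\frac{\cos(\gamma+3\varepsilon)}{2\cos(\gamma+\varepsilon)\cos2\varepsilon}=\frac12-\frac{\sigma(1+\sigma)}{1-2\sigma^2}.
\]
This is irrational, because $\sigma$ has degree $(\ell-1)/2>2$ over $\QQ$. On a lattice surface, parallel cylinders have commensurable moduli \cite{Ve}.
\end{proof}

We have shown that, for large $\ell$, every lattice quadrilateral appears in the list.

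\subsection{The three examples}
The rhombus has the same unfolding as the isosceles triangle with two angles $\pi/2\ell$, which is a lattice polygon by \cite{Ve}. The dart has the same unfolding as the triangle with angles $\pi/2\ell$ and $\pi/\ell$, which is a lattice polygon by \cite{Wa}.

The unfolding of the kite is a translation double cover of the regular $2\ell$-gon with opposite sides identified, which is a lattice surface \cite{Ve}. The cover is branched over a singular point and over the centre. The centre is a Weierstrass point, and the hyperelliptic involution is central in the affine group. So both branch points have finite orbits under that group, and the cover is a lattice surface by \cite{GJ}. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{EMMW}

\bibitem[BO]{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. \textbf{72} (1983).

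\bibitem[BF]{BF} F. Beukers and J. Forsg{\aa}rd, \emph{$\Gamma$-evaluations of hypergeometric series}, Ramanujan J. \textbf{58} (2022).

\bibitem[BM]{BM} I. Bouw and M. M\"oller, \emph{Teichm\"uller curves, triangle groups, and Lyapunov exponents}, Ann. of Math. \textbf{172} (2010).

\bibitem[Co]{Co} R. Coleman, \emph{Reciprocity laws on curves}, Compositio Math. \textbf{72} (1989).

\bibitem[DM]{DM} J. Dixon and B. Mortimer, \emph{Permutation groups}, Springer, 1996.

\bibitem[Dw]{Dw} B. Dwork, \emph{On the Boyarsky principle}, Amer. J. Math. \textbf{105} (1983).

\bibitem[DO]{DO} B. Dwork and A. Ogus, \emph{Canonical liftings of Jacobians}, Compositio Math. \textbf{58} (1986).

\bibitem[Eb]{Eb} A. Ebisu, \emph{Special values of the hypergeometric series}, Mem. Amer. Math. Soc. \textbf{248} (2017).

\bibitem[EMMW]{EMMW} A. Eskin, C. McMullen, R. Mukamel and A. Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. \textbf{33} (2020).

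\bibitem[GJ]{GJ} E. Gutkin and C. Judge, \emph{Affine mappings of translation surfaces: geometry and arithmetic}, Duke Math. J. \textbf{103} (2000).

\bibitem[Ka]{Ka} N. Katz, \emph{Travaux de Dwork}, S\'eminaire Bourbaki, exp. 409 (1971/72).

\bibitem[KS]{KS} R. Kenyon and J. Smillie, \emph{Billiards on rational-angled triangles}, Comment. Math. Helv. \textbf{75} (2000).

\bibitem[LNZ]{LNZ} A. Larsen, C. Norton and B. Zykoski, \emph{Strongly obtuse rational lattice triangles}, Trans. Amer. Math. Soc. \textbf{374} (2021); arXiv:2009.00174.

\bibitem[LS]{LS} F. Loeser and C. Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. \textbf{66} (1991); \emph{Caract\'erisation des $\mathcal D$-modules hyperg\'eom\'etriques irr\'eductibles sur le tore}, C. R. Acad. Sci. Paris \textbf{312} (1991) and \textbf{315} (1992).

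\bibitem[Ma]{Ma} B. Mazur, \emph{Frobenius and the Hodge filtration (estimates)}, Ann. of Math. \textbf{98} (1973).

\bibitem[MMW]{MMW} C. McMullen, R. Mukamel and A. Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. \textbf{185} (2017).

\bibitem[MW]{MW} M. Mirzakhani and A. Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. \textbf{167} (2018).

\bibitem[M\"o1]{Mo1} M. M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem[M\"o2]{Mo2} M. M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. \textbf{165} (2006).

\bibitem[Mn]{Mn} B. Moonen, \emph{Special subvarieties arising from families of cyclic covers of the projective line}, Doc. Math. \textbf{15} (2010).

\bibitem[Pu]{Pu} J.-C. Puchta, \emph{On triangular billiards}, Comment. Math. Helv. \textbf{76} (2001).

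\bibitem[ST]{ST} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. \textbf{88} (1968).

\bibitem[Ve]{Ve} W. Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. \textbf{97} (1989).

\bibitem[Wa]{Wa} C. Ward, \emph{Calculation of Fuchsian groups associated to billiards in a rational triangle}, Ergodic Theory Dynam. Systems \textbf{18} (1998).

\end{thebibliography}

\end{document}
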